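\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\GL}{{\rm GL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\X}{\mathbf X}
\newcommand{\V}{\mathbf V}
\newcommand{\W}{\mathbf W}
\newcommand{\J}{{\rm J}}
\newcommand{\Uu}{\mathcal U}
\newcommand{\Bb}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Oo}{\mathfrak O}
\newcommand{\m}{\mathfrak m}
\newcommand{\bb}{\mathfrak b}
\newcommand{\GG}{\mathsf G}
\newcommand{\ov}{\overline}

\title[Vanishing of mod $p$ representations is undecidable]{The vanishing of a finitely presented mod $p$ representation of $\GL_n$ is undecidable}
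\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a locally compact nonarchimedean field with residue field $\Fq$ of characteristic $p$. Suppose that $n\geq 8$; it is enough that $n\geq 6$ if $F\neq\Qp$, and that $n\geq 4$ if $q\neq p$. We show that every finitely presented algebra over $\Fq$ can be encoded in a finitely presented smooth mod $p$ representation of $\GL_n(F)$. It follows that no algorithm decides whether such a representation is zero, admissible, irreducible or of finite length. When $q\neq p$, no algorithm decides whether it has a nonzero admissible quotient.

The proof rests on a property of the universal module $\X$ attached to a pro-$p$ Iwahori subgroup: for a suitable group $\PGL_d(F)$ with $d\leq 4$, an extension of $\X^4$ by $\X^3$ embeds into $\X^3$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

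\section*{Introduction}

\subsection{Framework}

Let $F$ be a locally compact nonarchimedean field whose residue field has $q=p^f$ elements, and let $k$ be a finite field containing $\Fq$. Representations are smooth and have coefficients in $k$.

The mod $p$ theory of a split reductive group over $F$ is organized around the universal module $\X$, compactly induced from the trivial character of a pro-$p$ Iwahori subgroup $I$, and around its algebra of endomorphisms ${\rm H}$. The algebra is well behaved. It is finite over its finitely generated center \cite{Vig}, and Ollivier and Schneider \cite{OS} proved that it is Gorenstein by taking $I$-invariants in a resolution of $\X$ on the building. The representations are harder to reach. For $\PGL_2(\Qp)$, those generated by their $I$-invariants match the ${\rm H}$-modules \cite{Oll}. But already for this group, the complex attached to a representation on the building need not be exact before one takes invariants \cite[Remark 3.2]{OS}.

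The local way of constructing representations is by generators and relations. One divides a compactly induced representation by finitely many vectors, or one takes the degree zero homology of an equivariant coefficient system with finite dimensional stalks. The first thing to know about the outcome is whether it is zero. For $\GL_2(F)$ the building is a tree, and the diagrams of Pa\v{s}k\={u}nas and Breuil--Pa\v{s}k\={u}nas \cite{Pas,BP} give both a criterion for nonvanishing and a supply of admissible quotients. The tree also underlies much of what is known about finitely presented representations \cite{Hu,Sch,Wu,Sho}.

No such theory is available in higher rank. Abe, Henniart, Herzig and Vign\'eras ask whether certain finitely presented representations are nonzero, among them $\X\otimes_{\rm H}\m$ for a supersingular module $\m$ \cite[Questions 12 and 13]{AHHV}. Recent work on the universal supersingular representations of $\GL_n$ uses global methods in place of diagrams \cite{FLLMR}. Finitely presented representations also play a basic role in the categorical Langlands conjectures of Emerton, Gee and Hellmann \cite[\S6.1]{EGH}.

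We prove that, once $n$ is large enough, there can be no general effective criterion for $\GL_n(F)$, either for nonvanishing or (if $q\neq p$) for the existence of admissible quotients.

\subsection{Results}

Throughout the article we set
\begin{equation}\label{f:d}
d:=\begin{cases}2&\text{if }q\neq p,\\ 3&\text{if $q=p$ and }F\neq\Qp,\\ 4&\text{if }F=\Qp,\end{cases}
\end{equation}
and we let $\GG:=\GL_n(F)$ with $n\geq 2d$. The characteristic of $F$ is arbitrary.

\subsubsection{}
Fix a global field $F_0$ which is dense in $F$. A \emph{presentation} consists of a principal congruence subgroup $\mathsf K'$ of $\GG$, an integer $a\geq1$, and finitely many elements of $k[\GL_n(F_0)]^a$. It defines the quotient of $k[\GG/\mathsf K']^a$ by the subrepresentation generated by the images of these elements. Every finitely presented representation arises in this way.

\begin{theo}\label{theo:A}
No algorithm decides, given a presentation of a representation $V$ of $\GG$, whether
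\begin{itemize}
\item[i.] $V$ is zero;
\item[ii.] $V$ is admissible;
\item[iii.] $V$ has finite length;
\item[iv.] $V$ is irreducible;
\item[v.] (assuming $q\neq p$) $V$ has a nonzero admissible quotient.
\end{itemize}
Moreover, there is a single presentation for which no algorithm decides whether a given element of $k[\GL_n(F_0)]^a$ is zero in $V$.
\end{theo}

By contrast, every nonzero finitely presented representation of $\PGL_2(F)$ has a nonzero admissible quotient (Lemma \ref{lemm:rankone}).

\subsubsection{}
Theorem \ref{theo:A} follows from a construction which turns algebras into representations. Let $\Cc:=k\langle c_1,\dots,c_m\rangle$ be a free associative algebra.

\begin{theo}\label{theo:B}
There are a finitely presented representation $\V_\Cc$ of $\GG$ with trivial central character, a column $e=(e_1,\dots,e_a)^{\rm t}$ of generators of $\V_\Cc$, and $a\times a$ matrices $\Xi=(\Xi_1,\dots,\Xi_m)$ over $k[\GL_n(F_0)]$ with the following properties. For an algebra $\Bb=\Cc/(b_1,\dots,b_s)$, let $\V_\Bb$ be the quotient of $\V_\Cc$ by the subrepresentation generated by the entries of $b_1(\Xi)e,\dots,b_s(\Xi)e$. Then:
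\begin{itemize}
\item[i.] For $b\in\Cc$, the column $b(\Xi)e$ is zero in $\V_\Bb$ if and only if $b$ is zero in $\Bb$. In particular, $\V_\Bb=0$ if and only if $\Bb=0$.
\item[ii.] The pro-$p$ Iwahori invariants of $\V_\Bb$ have dimension at least $\dim_k\Bb$.
\item[iii.] If $\V_\Bb$ has a nonzero admissible quotient, then $\Bb$ has a nonzero finite dimensional module. The converse holds if $q\neq p$.
\end{itemize}
\end{theo}

As a by-product, the vanishing of a finitely presented $k[\Gamma]$-module is undecidable for every cocompact lattice $\Gamma$ of $\PGL_n(F)$ (Corollary \ref{coro:lattice}).

\subsubsection{}
The input from representation theory is the following statement (Theorem \ref{theo:paradox}).

\begin{theo}\label{theo:C}
Let $\X$ be the universal module of $\PGL_d(F)$. There is an exact sequence $0\to\X^3\to Y\to\X^4\to0$ in which $Y$ is isomorphic to a subrepresentation of $\X^3$.
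\end{theo}

We explain the idea. The module $\X$ embeds into a sum of copies of the universal tame principal series. We compare the first cohomology of the two sides for large compact subgroups of the unipotent radical. By the choice of $d$, that of $\X$ is larger by a definite amount. The excess produces ordinary vectors in the quotient, and these generate new copies of $\X$. The argument is in Section \ref{sec:paradox}, and the computations it needs are postponed to Section \ref{sec:exercises}.

Iterating Theorem \ref{theo:C} gives a finitely generated representation $N$ of $\PGL_d(F)$ on which $\Cc$ acts by endomorphisms, in such a way that tensoring with $N$ kills no nonzero $\Cc$-module. Section \ref{sec:algebra} shows that $N\otimes_\Cc\Bb\otimes_\Cc N$ is then a finitely \emph{presented} representation of $\PGL_d(F)\times\PGL_d(F)$. Parabolic induction carries it to $\GG$ (Section \ref{sec:induction}). Admissible quotients are treated in Section \ref{sec:adm}, and Theorem \ref{theo:A} is deduced in Section \ref{sec:unsolvable}.

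\subsubsection{}
The passage to a product of two groups is modeled on Mihailova's fiber product construction for free groups \cite{Mih}. The unsolvable problems from which we start are those of Novikov--Boone and of Slobodskoi. The closest earlier results to Theorem \ref{theo:C} are those which show that quotients of compact inductions by Hecke operators are large: see \cite{Sch,Wu} for $\GL_2$, and \cite{FLLMR}, where infinitely many principal series are found among the subquotients of certain universal supersingular representations of $\GL_n$. Le \cite{Le} was the first to use infinite diagrams to obtain pathological irreducible representations. The cohomological functors below are variants of those of Emerton \cite{Em} and Heyer \cite{Hey}, and their computation on principal series follows Hauseux \cite{Hau}.

We do not settle the cases $3\leq n<2d$. The representations $\V_\Bb$ are parabolically induced, and Theorem \ref{theo:A} does not answer the particular questions of \cite{AHHV}.

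\section{Free algebras and finite presentation}\label{sec:algebra}

Let $G$ be a locally profinite group. A representation of $G$ is \emph{finitely presented} if it is the cokernel of a map between finite sums of representations $k[G/U]$, with $U$ compact open. Equivalently, $\Hom_G(V,-)$ commutes with filtered colimits. We use the following standard facts without comment (see \cite[\S2]{Sho}).
\begin{itemize}
\item[--] A surjection from a finitely generated onto a finitely presented representation has a finitely generated kernel.
\item[--] Finite presentation is stable under extensions, and under quotients by finitely generated subrepresentations.
\item[--] The compact induction of a finite dimensional representation of a compact open subgroup is finitely presented.
\end{itemize}

Suppose given a finitely presented representation $E$, a finitely generated representation $Y$, and $G$-maps $\alpha,\beta_1,\dots,\beta_m:Y\to E$ such that
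\begin{equation}\label{f:surj}
\beta:=(\beta_1,\dots,\beta_m):Y\longrightarrow E^m\quad\text{is surjective.}
\end{equation}
For a left $\Cc$-module $\m$, let $N(\m)$ be the cokernel of
\[
\partial_\m:Y\otimes\m\longrightarrow E\otimes\m,\qquad y\otimes\mu\longmapsto\alpha y\otimes\mu-\sum_i\beta_iy\otimes c_i\mu .
\]
For a right module $\m'$, define the quotient $N'(\m')$ of $\m'\otimes E$ symmetrically. For a $(\Cc,\Cc)$-bimodule $\bb$, put $\W(\bb):=N(N'(\bb))$. This is the representation of $G\times G$ obtained from $E\otimes\bb\otimes E$ by imposing the relations
\begin{equation}\label{f:rel}
\begin{split}
\alpha y\otimes b\otimes v&=\sum_i\beta_iy\otimes c_ib\otimes v,\\
v\otimes b\otimes\alpha y&=\sum_i v\otimes bc_i\otimes\beta_iy
\end{split}
\end{equation}
for $y\in Y$, $v\in E$, $b\in\bb$. The functor $\W$ is right exact, and $\W(\m\otimes\m')=N(\m)\boxtimes N'(\m')$.

\begin{prop}\label{prop:fp}
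\begin{itemize}
\item[i.] $\W(\Cc\otimes\Cc)$ is finitely generated.
\item[ii.] $\W(\Cc)$ is finitely presented.
\end{itemize}
\end{prop}

\begin{proof}
i. Let $v\in E$ and let $w$ be a word in the $c_j$. By \eqref{f:surj} there is $y\in Y$ with $\beta_iy=v$ and $\beta_jy=0$ for $j\neq i$. Then $v\otimes c_iw=\alpha y\otimes w$ in $N(\Cc)$. By induction on the length of words, $N(\Cc)$ is a quotient of $E$. The same holds for $N'(\Cc)$.

ii. Let $\Cc_r$ be the span of the words of length $r$. Let $W_r$ be the quotient of $E\otimes\Cc_{\leq r}\otimes E$ by those relations \eqref{f:rel} in which $b$ is a word of length $<r$. Then $W_0=E\boxtimes E$ and $\W(\Cc)=\varinjlim W_r$. The relations which are added in passing from $W_r$ to $W_{r+1}$ have the form $\delta_\alpha(z)=\delta_\beta(z)$, where $z$ runs over
\[
D_r:=(Y\otimes\Cc_r\otimes E)\oplus(E\otimes\Cc_r\otimes Y).
\]
Here $\delta_\alpha:D_r\to W_r$ is given by the left hand sides of \eqref{f:rel}, and $\delta_\beta:D_r\to E\otimes\Cc_{r+1}\otimes E$ by the right hand sides. Since $\delta_\beta$ is surjective,
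\[
W_{r+1}=W_r/\delta_\alpha(\ker\delta_\beta).
\]
For $r=0$, the source of $\delta_\beta$ is finitely generated and its target is finitely presented. So its kernel is finitely generated, and $W_1$ is finitely presented.

Let $r\geq1$. Splitting off the first and last letters of a word identifies $\delta_\beta$ with the map
\[
(Y\otimes\Cc_{r-1}\otimes E^m)\oplus(E^m\otimes\Cc_{r-1}\otimes Y)\longrightarrow E^m\otimes\Cc_{r-1}\otimes E^m
\]
given by $\beta\otimes1\otimes1$ and $1\otimes1\otimes\beta$. As $\beta$ is surjective, the K\"unneth formula shows that its kernel is spanned by the elements $(y\otimes w\otimes\beta y',\,-\beta y\otimes w\otimes y')$ with $y,y'\in Y$ and $w\in\Cc_{r-1}$. The map $\delta_\alpha$ sends such an element to
\[
\sum_i\alpha y\otimes wc_i\otimes\beta_iy'-\sum_i\beta_iy\otimes c_iw\otimes\alpha y'.
\]
In $W_r$ both sums are equal to $\alpha y\otimes w\otimes\alpha y'$. Hence $W_{r+1}=W_r$, and $\W(\Cc)=W_1$.
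\end{proof}

We call a vector $x\in E$ \emph{faithful} if the map $\m\to N(\m)$, $\mu\mapsto x\otimes\mu$, is injective for every left $\Cc$-module $\m$. The same then holds for right modules and $N'$, because $\Cc$ has an anti-automorphism fixing the $c_i$. Applying both statements in turn, we see that for a faithful $x$ the map
\begin{equation}\label{f:faithful}
\bb\longrightarrow\W(\bb),\qquad b\longmapsto x\otimes b\otimes x,
\end{equation}
is injective for every bimodule $\bb$.

\section{The universal module}\label{sec:notation}

\subsection{}
Let $\Oo$ be the ring of integers of $F$ and $\pi$ a prime element. In Sections \ref{sec:notation}--\ref{sec:exercises} we put $G:=\PGL_d(F)$, with $d$ as in \eqref{f:d}, and $K:=\PGL_d(\Oo)$. Let $B=TU$ and $\ov B=T\ov U$ be the upper and lower triangular subgroups. Let $W_0$ be the Weyl group and $\nu:=d!$ its order. Put $U_0:=U\cap K$, $\ov U_0:=\ov U\cap K$ and $T^0:=T\cap K$, and let $T^1$ be the pro-$p$ Sylow subgroup of $T^0$. Let $I\subset K$ be the preimage of $U(\Fq)$. The universal module is
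\[
\X:=\ind_I^G(1)=\ind_K^G\,k[K/I].
\]

We have $T=\Lambda\times T(\Fq)\times T^1$, where $\Lambda$ consists of the diagonal matrices whose entries are powers of $\pi$. Let $\Lambda^+$ be the monoid of those $t\in\Lambda$ with $tU_0t^{-1}\subseteq U_0$. The ring $R:=k[\Lambda]$ is a domain, and
\[
A:=k[T/T^1]=\bigoplus_\psi A_\psi
\]
where $\psi$ runs over the characters of $T(\Fq)$ and each $A_\psi$ is free of rank one over $R$. The universal tame principal series is
\[
\Uu:=\Ind_{\ov B}^G(A)=\bigoplus_\psi\Uu_\psi,\qquad\Uu_\psi:=\Ind_{\ov B}^G(A_\psi).
\]
The ring $A$ acts on $\Uu$ by $G$-endomorphisms. We write this action as $a\cdot\phi$, to distinguish it from the action $g\phi$ of $G$ by right translation.

An irreducible representation $\sigma$ of $K$ is absolutely irreducible, and the natural map $\sigma^{U_0}\to\sigma_{\ov U_0}$ is an isomorphism of lines (see \cite[\S3]{HV}).

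\subsection{}
For a representation $V$ of $B$ define
\[
\J^i(V):=\varinjlim_{U'}H^i(U',V),
\]
where $U'$ runs over the compact open subgroups of $U$ and the transition maps are the corestrictions. These functors form a cohomological $\delta$-functor with values in representations of $T$, and they commute with direct sums. A vector $v\in V^{U_0}$ has a class $[v]\in\J^0(V)$. For $t\in\Lambda^+$ the vector
\[
\tau_tv:=\sum_{u\in U_0/tU_0t^{-1}}utv\ \in V^{U_0}
\]
has class $t[v]$.

The next three propositions are proved in Section \ref{sec:exercises}. In the first one, the canonical map is the one attached by Frobenius reciprocity to the projection $\sigma\to\sigma_{\ov U_0}$.

\begin{prop}\label{prop:satake}
Let $\sigma$ be an irreducible representation of $K$, or let $\sigma=k[K/I]$. The canonical map
\[
\ind_K^G\sigma\longrightarrow\Ind_{\ov B}^G\big(k[T]\otimes_{k[T^0]}\sigma_{\ov U_0}\big)
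\]
is injective. In particular $\X$ embeds into $\Uu^\nu$.
\end{prop}

\begin{prop}\label{prop:hecke}
For each $\psi$ there is an irreducible representation $\sigma_\psi$ of $K$, whose line $\sigma_\psi^{U_0}=kv_\psi$ affords $\psi$, with the following property. Let $V$ be a representation of $G$ and let $v\in V^{U_0T^1}$ transform by $\psi$ under $T(\Fq)$. For some $t\in\Lambda^+$ there is a $G$-map $\ind_K^G\sigma_\psi\to V$ which sends $v_\psi$ to $\tau_tv$.
\end{prop}

\begin{prop}\label{prop:J}
\begin{itemize}
\item[i.] For a finite dimensional representation $\sigma$ of $K$ we have $\J^0(\ind_K^G\sigma)=k[T]\otimes_{k[T^0]}\sigma^{U_0}$. In particular $\J^0(\X)\cong A^\nu$, and the class of ${\rm char}_I$ is part of a basis.
\item[ii.] $\J^0(\Uu)\cong A$. If $F\neq\Qp$ then $\J^1(\Uu)=0$. If $F=\Qp$ then $\J^1(\Uu)$ is a successive extension of at most $3$ copies of $A$.
\item[iii.] $\J^1(\X)$ contains $A^{2\nu}$ if $F\neq\Qp$, and it contains $A^{13\nu/3}$ if $F=\Qp$.
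\end{itemize}
\end{prop}

\section{A paradoxical embedding}\label{sec:paradox}

\subsection{}
The functor $\J^0$ detects subrepresentations of $\Uu$, and it can be used to construct embeddings.

\begin{lemm}\label{lemm:detect}
\begin{itemize}
\item[i.] If $\sigma$ is an irreducible representation of $K$, every nonzero $G$-map $\ind_K^G\sigma\to\Uu_\psi$ is injective.
\item[ii.] A nonzero subrepresentation $Z$ of a direct sum of copies of $\Uu$ satisfies $\J^0(Z)\neq0$.
\end{itemize}
\end{lemm}

\begin{proof}
i. By Frobenius reciprocity and the Iwasawa decomposition, these maps correspond to the elements of $\Hom_{T^0}(\sigma_{\ov U_0},A_\psi)$. So a nonzero one is the canonical map of Proposition \ref{prop:satake}, followed by multiplication by a nonzero element of $R$. Both are injective.

ii. The representation $Z$ contains an irreducible representation $\sigma$ of $K$. The resulting map $\ind_K^G\sigma\to Z$ has a nonzero component in some copy of some $\Uu_\psi$, so it is injective by i. Therefore $\J^0(Z)$ contains $\J^0(\ind_K^G\sigma)$, which is nonzero by Proposition \ref{prop:J}.i.
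\end{proof}

\begin{lemm}\label{lemm:embed}
Let $V$ be a representation of $G$, and let $L\subseteq\J^0(V)$ be a $T$-subrepresentation isomorphic to $A^r$. Every finitely generated subrepresentation $Z$ of $\Uu^r$ admits an embedding $\alpha:Z\to V$ such that the image of $\J^0(\alpha)$ lies in $L$.
\end{lemm}

\begin{proof}
Put $Q:=\bigoplus_\psi\ind_K^G\sigma_\psi$. By Proposition \ref{prop:J}.i we have $\J^0(Q)=A$, the summand $A_\psi$ being generated by $[v_\psi]$.

We first realize $Q$ inside $\Uu$. For $t\in\Lambda^+$, let $\phi_{\psi,t}\in\Uu_\psi$ be the function with support $\ov B\,tU_0t^{-1}$ whose value on $tU_0t^{-1}$ is the unit of $A_\psi$. Put $\phi_\psi:=\phi_{\psi,1}$. Then
\begin{equation}\label{f:phi}
t\phi_\psi=t\cdot\phi_{\psi,t}\qquad\text{and}\qquad\tau_t\phi_\psi=t\cdot\phi_\psi .
\end{equation}
By Proposition \ref{prop:hecke} and the second identity, there is a map $\ind_K^G\sigma_\psi\to\Uu_\psi$ sending $v_\psi$ to $\phi_\psi$. It is injective by Lemma \ref{lemm:detect}.i. So we may identify $Q$ with the subrepresentation of $\Uu$ generated by the $\phi_\psi$.

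By the first identity in \eqref{f:phi}, the subrepresentation $R\cdot Q$ contains all functions with support in the open cell $\ov BU$. Since the translates of this cell cover $G$, we get $R\cdot Q=\Uu$. By the second identity, $\Lambda^+\cdot Q\subseteq Q$. Hence $t\cdot Z\subseteq Q^r$ for some $t\in\Lambda^+$, and it suffices to treat the case $Z=Q^r$.

Let $\xi$ be a generator of one of the summands $A_\psi$ of $L\cong A^r$. Represent it by a vector $v$ fixed by $U'=t^{-1}U_0t$, for some $t\in\Lambda^+$. The group $T^0$ normalizes $U'$, and the orbit $T^0v$ is finite. As $\xi$ is fixed by $T^1$, we may therefore assume that $v$ is fixed by $T^1$, after enlarging $U'$ and replacing $v$ by its trace. We may also project $v$ to the $\psi$-eigenspace of $T(\Fq)$. Proposition \ref{prop:hecke}, applied to $tv$, gives a map $\ind_K^G\sigma_\psi\to V$ under which $[v_\psi]$ goes to $t'\xi$ for some $t'\in\Lambda$.

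Summing over all summands of $L$, we obtain $\alpha:Q^r\to V$ such that $\J^0(\alpha)$ is an isomorphism onto $L$. The kernel of $\alpha$ is a subrepresentation of $\Uu^r$ on which $\J^0$ vanishes. It is zero by Lemma \ref{lemm:detect}.ii.
\end{proof}

\subsection{}
From now on we view $\X$ as a subrepresentation of $\Uu^\nu$. The map $\J^0(\X)\to\J^0(\Uu^\nu)$ is an injection between free $A$-modules of rank $\nu$. Hence
\begin{equation}\label{f:torsion}
\J^0(\Uu^\nu)/\J^0(\X)\ \text{ is killed by a nonzero element }a_0\in R.
\end{equation}

\begin{theo}\label{theo:paradox}
There is a finitely generated subrepresentation $Y_1$ of $\Uu^{3\nu}$ which contains $\X^3$, satisfies $Y_1/\X^3\cong\X^4$, and embeds into $\X^3$.
\end{theo}

\begin{proof}
Consider the exact sequence of representations of $T$
\[
0\longrightarrow\J^0(\Uu^\nu)/\J^0(\X)\longrightarrow\J^0(\Uu^\nu/\X)\longrightarrow\J^1(\X)\longrightarrow\J^1(\Uu^\nu).
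\]
We compare $R$-ranks in each eigenspace of $T(\Fq)$, using Proposition \ref{prop:J}.ii and iii. If $F\neq\Qp$, the kernel of the last map contains $A^{2\nu}$. If $F=\Qp$, it contains a free $A$-module of rank $13\nu/3-3\nu=4\nu/3$. So in all cases the kernel for $\X^3$ in place of $\X$ contains a submodule $L\cong A^{4\nu}$.

Let $\widetilde L$ be the preimage of $L$ in $\J^0(\Uu^{3\nu}/\X^3)$. By \eqref{f:torsion}, multiplication by $a_0$ on $\widetilde L$ factors through a $T$-map $L\to\widetilde L$. This map is injective, because its composite with $\widetilde L\to L$ is multiplication by $a_0$. Thus $\J^0(\Uu^{3\nu}/\X^3)$ contains $A^{4\nu}$.

By Lemma \ref{lemm:embed}, the finitely generated subrepresentation $\X^4$ of $\Uu^{4\nu}$ embeds into $\Uu^{3\nu}/\X^3$. Let $Y_1\subseteq\Uu^{3\nu}$ be the preimage of its image. It is finitely generated. Since $\J^0(\X^3)\cong A^{3\nu}$, the same lemma embeds $Y_1$ into $\X^3$.
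\end{proof}

\begin{coro}\label{coro:system}
Let $E:=\X^3$ and $x:=({\rm char}_I,0,0)\in E^I$. For every $m\geq1$ there are a finitely generated representation $Y$ and maps $\alpha,\beta_1,\dots,\beta_m:Y\to E$ which satisfy \eqref{f:surj}, and for which $x$ is faithful.
\end{coro}

\begin{proof}
Fix $t\neq1$ in $\Lambda$. The submodule $L:=(t-1)\J^0(E)$ is isomorphic to $A^{3\nu}$, and it does not contain $[x]$ by Proposition \ref{prop:J}.i. By Lemma \ref{lemm:embed} we can choose an embedding $\alpha:Y_1\to E$ such that the image of $\J^0(\alpha)$ lies in $L$.

We construct finitely generated subrepresentations $Y_1\supseteq Y_2\supseteq\cdots$, all containing the subrepresentation $\X^3\subseteq\Uu^{3\nu}$, together with surjections $\gamma_j:Y_j\to\X^{3+j}$ which vanish on it. Theorem \ref{theo:paradox} provides $\gamma_1$. Given $\gamma_j:Y_j\to E\oplus\X^j$, put
\[
Y_{j+1}:=\gamma_j^{-1}\big(\alpha(Y_1)\oplus\X^j\big),\qquad\gamma_{j+1}:=(\gamma_1\alpha^{-1}\oplus{\rm id})\circ\gamma_j .
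\]
The representation $Y_{j+1}$ is finitely generated because $\ker\gamma_j$ is. Choose $j$ with $3+j\geq3m$. Let $Y:=Y_j$, and let $\beta$ be $\gamma_j$ followed by a projection onto $\X^{3m}=E^m$. We restrict $\alpha$ to $Y$.

The map $\J^0(\beta)$ factors through $\J^0(Y)/\J^0(\X^3)$. This module is $R$-torsion by \eqref{f:torsion}, whereas $\J^0(E^m)$ is torsion free. So $\J^0(\beta)=0$. For a left $\Cc$-module $\m$ we therefore have
\[
\J^0(\partial_\m)=\J^0(\alpha)\otimes{\rm id}_\m ,
\]
which is injective. As $Y\otimes\m$ is contained in a direct sum of copies of $\Uu$, Lemma \ref{lemm:detect}.ii shows that $\partial_\m$ is injective.

Suppose now that $x\otimes\mu=\partial_\m(z)$. Then $z$ is fixed by $U_0$, since $x$ is. Taking classes, we find $[x]\otimes\mu\in L\otimes\m$. This forces $\mu=0$.
\end{proof}

\section{Exercises in restriction and corestriction}\label{sec:exercises}

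\subsection{Proof of Proposition \ref{prop:satake}}
The argument is the usual triangularity of the Satake transform (compare \cite{Her,HV}).

We first check that $\sigma^{U_0}\to\sigma_{\ov U_0}$ is injective. This is known for irreducible $\sigma$. For $\sigma=k[K/I]$ we work in the finite group $G(\Fq)$, and we drop $\Fq$ from the notation. Let $\mathcal N$ be the normalizer of the torus, in the sense of algebraic groups. The sums $S_g$ of the cosets in $UgU/U$, for $g\in\mathcal N$, form a basis of $\sigma^{U_0}$. The double cosets $\ov UgU$ form a basis of $\sigma_{\ov U_0}$. Recall that $\ov BwB$ meets $Bw'B$ only if $w\leq w'$, and that $\ov BwB\cap BwB=wB$. Take a nonzero combination of the $S_g$, and choose $g$ in its support with maximal image in $W_0$. Then the coefficient of $\ov UgU$ in its image equals the coefficient of $S_g$, which is nonzero. We also see that $\sigma_{\ov U_0}$ is free of rank $\nu$ over $k[T(\Fq)]$, so that the target in the proposition is $\Uu^\nu$.

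Write $\ind_K^G\sigma=k[G]\otimes_{k[K]}\sigma$. The canonical map sends $\phi$ to the function $g\mapsto s(g\phi)$, where $s(\ov ut\otimes v)=t\otimes\ov v$ for $\ov u\in\ov U$, $t\in T$, $v\in\sigma$. Its kernel is thus a subrepresentation on which $s$ vanishes. Suppose that it contains some $\phi\neq0$.

Among the $t\in\Lambda^+$ such that $KtK$ meets the support of $\phi$, choose one which is maximal for the dominance order. After translating by $K$, we may assume that the component $t\otimes v$ of $\phi$ at $tK$ is nonzero. The subgroup $tU_0t^{-1}$ of $K$ acts on this component through the action of $U_0$ on $v$. As $U_0$ is pro-$p$, we can replace $\phi$ by an element of $k[tU_0t^{-1}]\phi$ for which $v$ is nonzero and fixed by $U_0$.

By \cite[4.4.4]{BT}, the set $\ov UtK$ meets $Kt'K$, for $t'\in\Lambda^+$, only if $t\leq t'$, and $\ov UtK\cap KtK=tK$. So the component of $s(\phi)$ at $t$ is $t\otimes\ov v\neq0$. This is a contradiction.\qed

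\subsection{Proof of Proposition \ref{prop:hecke}}
In the representation $k[G(\Fq)]\otimes_{k[\ov B(\Fq)]}\psi$, consider the vector $v_\psi:=\sum_{u\in U(\Fq)}u\otimes1$. By Carter and Lusztig \cite[\S7]{CL}, it generates an irreducible subrepresentation $\sigma_\psi$. It is fixed by $U(\Fq)$ and transforms by $\psi$.

Let $U_1$ be the kernel of $U_0\to U(\Fq)$, and let $\ov I=U_1T^1\ov U_0$ be the preimage of $\ov U(\Fq)$ in $K$. Choose $t\in\Lambda^+$ such that $tU_0t^{-1}\subseteq U_1$ and such that $tv$ is fixed by $\ov U_0$. Then $tv$ is fixed by
\[
\ov I\cap tIt^{-1}=(tU_0t^{-1})\,T^1\,\ov U_0 .
\]
Its trace $v_1:=\sum_{u\in U_1/tU_0t^{-1}}utv$ is therefore fixed by $\ov I$, and it transforms by $\psi$. So there is a $K$-map from the above induced representation to $V$ with $1\otimes1\mapsto v_1$. It sends $v_\psi$ to $\sum_{u\in U_0/U_1}uv_1=\tau_tv$. We conclude by Frobenius reciprocity.\qed

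\subsection{}
The proof of Proposition \ref{prop:J} needs two lemmas. For a closed subgroup $S$ of $U$ and a representation $\sigma$ of $S$, put $\J^i_S(\sigma):=\varinjlim_{U'}H^i(S\cap U',\sigma)$, again along corestrictions. If $S$ is compact, this is $H^i(S,\sigma)$.

\begin{lemm}\label{lemm:shapiro}
We have $\J^i(\ind_S^U\sigma)=\J^i_S(\sigma)$.
\end{lemm}

\begin{proof}
Let $V_{U'}\subseteq\ind_S^U\sigma$ be the space of functions with support in $SU'$. These spaces exhaust the representation, and cohomology commutes with filtered colimits. So the left hand side is $\varinjlim H^i(U',V_{U'})$. Shapiro's isomorphism $H^i(U',V_{U'})\cong H^i(S\cap U',\sigma)$ is restriction followed by evaluation at $1$. For $U'\subseteq U''$, the double coset formula shows that it carries the transition map to the corestriction from $S\cap U'$ to $S\cap U''$: evaluation at $1$ kills the terms of the nontrivial double cosets.
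\end{proof}

\begin{lemm}\label{lemm:cores}
Let $S\subseteq U$ be the product of the root groups for a closed set of $\ell\geq1$ positive roots. Then $\J^0_S(k)=0$. If $F\neq\Qp$ or $\ell\geq2$, then $\J^1_S(k)=0$. In the remaining case $\dim\J^1_S(k)\leq1$.
\end{lemm}

\begin{proof}
In degree zero the transition maps are multiplication by an index, which is eventually divisible by $p$. If $S\cong\Qp$, each group in the limit defining $\J^1_S(k)$ is one dimensional. Suppose from now on that $F\neq\Qp$ or $\ell\geq2$.

Consider first a vector group $F^j$, with $F\neq\Qp$ or $j\geq2$, and an $\Oo$-lattice $D$ in it. The corestriction to $\pi^{-c}D$ of $\chi\in\Hom(D,k)$ is the character $z\mapsto\chi(q^{jc}z)$. If $F$ has characteristic $p$, it is trivial for $c\geq1$. Otherwise $q^{jc}\pi^{-c}$ has valuation $(j[F:\Qp]-1)c\geq c$. It is then divisible by $p$ for large $c$, and the corestriction is again trivial.

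The group $S$ has a normal subgroup $S_1$ of this kind, on which it acts linearly. If $F\neq\Qp$, take the root group of a root of maximal height. Otherwise, take the product of the root groups of two roots whose heights are at least those of all the others.

Let $S'\subseteq S$ be compact open and $\chi\in\Hom(S',k)$. Choose an $S'$-stable lattice $D\subseteq S_1$ which contains $S'\cap S_1$. After enlarging $S'$ to $S'D$, we may assume that $S'\cap S_1=D$. Let $\chi_c$ be the corestriction of $\chi$ to $S'_c:=S'\cdot\pi^{-c}D$. By the double coset formula, its restriction to $\pi^{-c}D$ is the corestriction of $\chi|_D$. So this restriction is trivial for large $c$. Then $\chi_c$ factors through $S'/D$, and hence extends to $S'_{c+1}$. Its corestriction to $S'_{c+1}$ is $[S'_{c+1}:S'_c]$ times this extension, which is zero.
\end{proof}

\subsection{Proof of Proposition \ref{prop:J}}
i. By the Iwasawa decomposition, $\ind_K^G\sigma$ is the direct sum of the translates under $\Lambda$ of $\ind_{U_0}^U\sigma$. Apply Lemma \ref{lemm:shapiro}. For $\sigma=k[K/I]$, the space $\sigma^{U_0}$ is free over $k[T(\Fq)]$ on the characteristic functions of the sets $IwI$, $w\in W_0$.

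ii. The Bruhat decomposition gives a filtration of $\Uu$ by $B$-subrepresentations, with one graded piece for each $w\in W_0$. As a representation of $U$, this piece is $A\otimes\ind_{S_w}^U(k)$, where $S_w:=U\cap w^{-1}\ov Uw$ is a product of $\ell(w)$ root groups. The torus acts on the factor $A$ through its conjugate by $w$. By Lemma \ref{lemm:shapiro}, the value of $\J^i$ on the piece is $A\otimes\J^i_{S_w}(k)$.

The piece for $w=1$ is the subrepresentation of functions with support in the open cell. It contributes $A$ in degree $0$ and nothing in degree $1$. By Lemma \ref{lemm:cores}, the other pieces contribute nothing in degree $0$. They contribute in degree $1$ only if $F=\Qp$ and $\ell(w)=1$. In that case $d=4$, so there are three such $w$, and each gives either zero or a twist of $A$ by a character. Such a twist is isomorphic to $A$.

iii. The $B$-orbits in $G/I$ are indexed by $W_0$, so Lemma \ref{lemm:shapiro} gives
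\[
\J^1(\X)=\bigoplus_{w\in W_0}k[T]\otimes_{k[T^1]}\Hom(U\cap wIw^{-1},k).
\]
It therefore suffices to exhibit enough linearly independent characters of the groups $U\cap wIw^{-1}$ which are fixed by $T^1$.

The group $U\cap wIw^{-1}$ consists of the unitriangular matrices $u$ with $u_{ij}\in\pi^{l_{ij}}\Oo$ for $i<j$. Here $l_{ij}=0$ if $w^{-1}(i)<w^{-1}(j)$, and $l_{ij}=1$ otherwise. Call the pair $i<j$ \emph{free} for $w$ if $l_{ih}+l_{hj}>l_{ij}$ whenever $i<h<j$. For a free pair and an embedding $\iota:\Fq\to k$, the function
\[
u\longmapsto\iota(\pi^{-l_{ij}}u_{ij}\bmod\pi)
\]
is a homomorphism. It is fixed by $T^1$. Evaluation on root groups shows that these homomorphisms are linearly independent.

The pairs $(i,i+1)$ are always free. They give $(d-1)f$ characters for each $w$. If $F\neq\Qp$, this number is at least $2$ by \eqref{f:d}.

Let $F=\Qp$ and $d=4$. The inequality $l_{ih}+l_{hj}>l_{ij}$ holds exactly when $(w^{-1}(i),w^{-1}(h),w^{-1}(j))$ is in decreasing cyclic order. So each of the two pairs with $j-i=2$ is free for one half of the $w$, and the pair $(1,4)$ is free for one third of them. The total is $\nu(3+2\cdot\frac12+\frac13)=13\nu/3$.\qed

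\section{Parabolic induction}\label{sec:induction}

Let $\mathsf P$ be a standard parabolic subgroup of $\GG=\GL_n(F)$ with Levi factor
\[
\mathsf M=\GL_d(F)\times\GL_d(F)\times(F^\times)^{n-2d}.
\]
If $\mathsf Z$ is the center of $\mathsf M$, then $\mathsf M/\mathsf Z=G\times G$. We write $\Ind$ for inflation from $G\times G$ to $\mathsf P$ followed by induction to $\GG$. This functor is exact and faithful, and it preserves admissibility.

\begin{lemm}\label{lemm:ind}
The functor $\Ind$ preserves finite generation and finite presentation.
\end{lemm}

\begin{proof}
By exactness, it suffices to show that $\Ind(\ind_{K\times K}^{G\times G}\tau)$ is finitely presented when $\tau$ is irreducible. This can be checked after extending scalars to an algebraic closure of $k$.

Put $\mathsf K:=\GL_n(\Oo)$ and $\mathsf M_0:=\mathsf M\cap\mathsf K$, and inflate $\tau$ to $\mathsf M_0$. We use the following results of Henniart and Vign\'eras \cite[Proposition 1.1, Theorem 1.2 and \S3]{HV}, which extend those of Herzig \cite{Her}. There is an irreducible representation $\sigma$ of $\mathsf K$ (the $\mathsf M$-coregular one with coinvariants $\tau$) such that:
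\begin{itemize}
\item[--] the Satake homomorphism $\End_\GG(\ind_{\mathsf K}^\GG\sigma)\to\End_{\mathsf M}(\ind_{\mathsf M_0}^{\mathsf M}\tau)$ is injective, and is the localization at an element which maps to the action of some $z_1\in\mathsf Z$;
\item[--] the corresponding localization of $\ind_{\mathsf K}^\GG\sigma$ is isomorphic to $\Ind_{\mathsf P}^\GG(\ind_{\mathsf M_0}^{\mathsf M}\tau)$, compatibly with the Satake homomorphism.
\end{itemize}
Complete $z_1$ to a family $z_1,\dots,z_r$ which generates $\mathsf Z$ modulo $\mathsf Z\cap\mathsf M_0$. After multiplying $z_2,\dots,z_r$ by a power of $z_1$, we may assume that each $z_i$ is the Satake transform of an endomorphism $T_i$. The $T_i$ commute with each other.

The representation $\ind_{K\times K}^{G\times G}\tau$ is the quotient of $\ind_{\mathsf M_0}^{\mathsf M}\tau$ by the images of the $z_i-1$. So its induction is the localization at $T_1$ of
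\[
\ind_{\mathsf K}^\GG\sigma\Big/\sum_i(T_i-1)\ind_{\mathsf K}^\GG\sigma .
\]
This representation is finitely presented. It is equal to its localization, because $T_1$ acts on it as the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:B}.i and ii]
Take the data $(E,Y,\alpha,\beta,x)$ of Corollary \ref{coro:system}, and let $\W$ be the functor of Section \ref{sec:algebra}. Put
\[
\V^\sharp:=\Ind\W(\Cc\otimes\Cc)\qquad\text{and}\qquad\V_\Cc:=\Ind\W(\Cc).
\]
By Proposition \ref{prop:fp} and Lemma \ref{lemm:ind}, the first is finitely generated and the second is finitely presented. The center of $\GG$ acts trivially on both. The multiplication of $\Cc$ induces a surjection $\V^\sharp\to\V_\Cc$.

For $b\in\Cc$, the bimodule endomorphism $u\otimes u'\mapsto ub\otimes u'$ of $\Cc\otimes\Cc$ induces a $\GG$-endomorphism $\rho(b)$ of $\V^\sharp$. We have $\rho(bb')=\rho(b')\rho(b)$. Choose a column $e$ of generators of $\V^\sharp$, and matrices $\Xi_i$ over $k[\GG]$ with $\rho(c_i)e=\Xi_ie$. Since the entries of $e$ are smooth and $\GL_n(F_0)$ is dense in $\GG$, we may take the $\Xi_i$ over $k[\GL_n(F_0)]$. As $\rho(b)$ commutes with $\GG$, induction on the length of words gives
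\begin{equation}\label{f:Xi}
\rho(b)e=b(\Xi)e\qquad\text{for all }b\in\Cc.
\end{equation}
We also write $e$ for the image of this column in $\V_\Cc$.

The algebra $\Bb=\Cc/(b_1,\dots,b_s)$ is the cokernel of the bimodule map $(\Cc\otimes\Cc)^s\to\Cc$ whose $j$-th component is $u\otimes u'\mapsto ub_ju'$. The functor $\Ind\circ\W$ is right exact, so \eqref{f:Xi} shows that
\[
\V_\Bb=\Ind\W(\Bb).
\]

i. The column $b(\Xi)e$ vanishes in $\V_\Bb$ if and only if the composite of $\rho(b)$ with $\V^\sharp\to\V_\Bb$ is zero. As $\Ind$ is faithful, this means that $u\otimes u'\mapsto ubu'$ induces the zero map $\W(\Cc\otimes\Cc)\to\W(\Bb)$. That is the case if $b$ is zero in $\Bb$. If $b$ is not zero in $\Bb$, the image of this map contains $x\otimes b\otimes x$, which is nonzero by \eqref{f:faithful}. For the last assertion take $b=1$.

ii. By \eqref{f:faithful}, $\Bb$ embeds into $\W(\Bb)^{I\times I}$. Let $\mathsf I$ be the standard pro-$p$ Iwahori subgroup of $\GG$. The image of $\mathsf P\cap\mathsf I$ in $G\times G$ is $I\times I$. So each vector in $\W(\Bb)^{I\times I}$ is the value at $1$ of an $\mathsf I$-invariant function in $\V_\Bb$ with support in $\mathsf P\mathsf I$.
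\end{proof}

\section{Admissible quotients}\label{sec:adm}

The proof of the next lemma is a linear version of M.~Hall's method of completing partial permutations \cite{Hall}. For related constructions with injective envelopes, see \cite{Pas,BP}.

\begin{lemm}\label{lemm:rankone}
Let $V$ be a finitely presented representation of $\PGL_2(F)$, and let $D_0\subseteq V$ be a finite dimensional subspace. There is a map from $V$ to an admissible representation which is injective on $D_0$.
\end{lemm}

\begin{proof}
The group $\PGL_2(F)$ has a cocompact lattice \cite{Lub}. Such a lattice acts properly and cocompactly on a tree, so it has a finitely generated free subgroup $\Gamma$ of finite index \cite[II.2.6]{Ser}. For $U'$ compact open, $k[\PGL_2(F)/U']$ is a free $k[\Gamma]$-module of finite rank. Hence $V$ is a finitely presented $k[\Gamma]$-module.

Choose generators $v_j$ and finitely many defining relations of this module. Let $D$ be the span of the $gv_j$, where $g\in\Gamma$ has length at most $r$. Take $r$ so large that $D\supseteq D_0$, and that the relations only involve elements of length at most $r$. Each free generator $\gamma$ of $\Gamma$ induces an isomorphism $D\cap\gamma^{-1}D\to\gamma D\cap D$. Extend it arbitrarily to an automorphism of $D$.

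This makes $D$ a $\Gamma$-module in which the elements of length at most $r$ act on the $v_j$ as they do in $V$. The relations therefore hold in $D$, and we get a $\Gamma$-map $V\to D$ which is the identity on $D$. By Frobenius reciprocity it gives a map $V\to\Ind_\Gamma^{\PGL_2(F)}D$ which is injective on $D$. The target is admissible because $\Gamma$ is cocompact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:B}.iii]
Let $\Pi$ be a nonzero admissible quotient of $\V_\Bb$, and let $\varphi:\V^\sharp\to\V_\Bb\to\Pi$ be the composite map. The space $\Hom_\GG(\V^\sharp,\Pi)$ is finite dimensional, because $\V^\sharp$ is finitely generated. It is a left $\Cc$-module through $b\cdot\varphi':=\varphi'\circ\rho(b)$. By part i, the ideal $(b_1,\dots,b_s)$ kills $\varphi$. As this ideal is two-sided, $\Cc\cdot\varphi$ is a nonzero finite dimensional $\Bb$-module.

Conversely, suppose that $q\neq p$, so that $G=\PGL_2(F)$. Let $\m$ be a nonzero finite dimensional left $\Bb$-module, with dual $\m^*$. The representations $N(\m)$ and $N'(\m^*)$ are finitely presented. Since $x$ is faithful, Lemma \ref{lemm:rankone} gives maps $N(\m)\to\Pi_1$ and $N'(\m^*)\to\Pi_2$ to admissible representations, for which the induced maps $\m\to\Pi_1$ and $\m^*\to\Pi_2$ are injective. The bimodule map $\Bb\to\End_k(\m)=\m\otimes\m^*$ induces
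\[
\W(\Bb)\longrightarrow N(\m)\boxtimes N'(\m^*)\longrightarrow\Pi_1\boxtimes\Pi_2 .
\]
This composite sends $x\otimes1\otimes x$ to the image of ${\rm id}_\m$, which is nonzero. Applying $\Ind$, we obtain a nonzero map from $\V_\Bb$ to an admissible representation.
\end{proof}

\section{Unsolvable problems}\label{sec:unsolvable}

We use two results from group theory.
\begin{itemize}
\item[(N)] There is a finitely presented group $\Delta$ for which no algorithm decides whether a word represents the identity (Novikov \cite{Nov}, Boone \cite{Boo}).
\item[(S)] There is a finitely presented group $\Delta$ for which no algorithm decides whether a word represents the identity in every finite quotient (Slobodskoi \cite{Slo}; see \cite[\S2]{BW}).
\end{itemize}
Let $\Delta$ be a finitely presented group and $w$ a word in its generators. Let $\Bb_w$ be the algebra obtained from $k[\Delta]$ by adjoining noncommuting variables $x_1,x_2,y_1,y_2$ and a central variable $z$, subject to the relation
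\begin{equation}\label{f:Bw}
x_1(w-1)y_1+x_2(w-1)y_2=1 .
\end{equation}
It is a finitely presented algebra, on a set of generators which does not depend on $w$.

\begin{lemm}\label{lemm:Bw}
\begin{itemize}
\item[i.] If $w=1$ in $\Delta$, then $\Bb_w=0$. Otherwise the ideals $(z^i)$, $i\geq0$, are pairwise distinct.
\item[ii.] $\Bb_w$ has a nonzero finite dimensional module if and only if $w$ is nontrivial in some finite quotient of $\Delta$.
\end{itemize}
\end{lemm}

\begin{proof}
If $w=1$, then \eqref{f:Bw} reads $0=1$. Let $\Delta'$ be any quotient of $\Delta$ in which $w\neq1$, and put $\m:=k[\Delta']$. This is a free module over the group algebra of $\langle w\rangle$, so twice the rank of $w-1$ on $\m$ is at least $\dim\m$. We can therefore write $\m=\m_1\oplus\m_2$ with each $\dim\m_i$ at most this rank. The projection onto $\m_i$ then has the form $x_i(w-1)y_i$ with $x_i,y_i\in\End_k(\m)$. So $\m\otimes k[z]$ is a $\Bb_w$-module, and so is $\m$ with $z$ acting by zero.

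Taking $\Delta'=\Delta$ proves i, and taking $\Delta'$ finite proves one half of ii. For the other half, $\Delta$ acts on a finite dimensional module through a finite quotient, because $k$ is finite. If the module is nonzero, then $w$ acts nontrivially by \eqref{f:Bw}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:A}]
Let $\Delta$ be as in (N). Apply Theorem \ref{theo:B} to the free algebra on the generators of the $\Bb_w$, and fix a presentation of $\V_\Cc$ on the generators $e$. This presentation and the matrices $\Xi_i$ are a finite amount of data, independent of $w$. A presentation of $V_w:=\V_{\Bb_w}$ is obtained by substituting the $\Xi_i$ into the relations of $\Bb_w$, so it can be computed from $w$.

If $w=1$, then $V_w=0$. Suppose that $w\neq1$. By Lemma \ref{lemm:Bw}.i and Theorem \ref{theo:B}.i, the quotients of $V_w$ attached to the algebras $\Bb_w/(z^i)$ have pairwise distinct kernels, which form a chain. So $V_w$ has infinite length. Moreover $\Bb_w$ is infinite dimensional, so $V_w$ is not admissible by Theorem \ref{theo:B}.ii. An algorithm for i, ii or iii would therefore solve the word problem of $\Delta$. So would an algorithm for iv, applied to the direct sum of $V_w$ and the trivial representation.

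For v, take $\Delta$ as in (S). By Theorem \ref{theo:B}.iii and Lemma \ref{lemm:Bw}.ii, the representation $V_w$ has a nonzero admissible quotient if and only if $w$ is nontrivial in some finite quotient of $\Delta$.

For the last assertion take $\Bb=k[\Delta]$, with $\Delta$ as in (N). By Theorem \ref{theo:B}.i, the entries of $(w-1)(\Xi)e$ all vanish in $\V_\Bb$ if and only if $w=1$.
\end{proof}

The proof shows that Theorem \ref{theo:A} remains true if one fixes a suitable level $\mathsf K'$ and number of generators $a$, and only considers representations with trivial central character. It also applies to discrete groups.

\begin{coro}\label{coro:lattice}
Let $\Gamma$ be a cocompact lattice in $\PGL_n(F)$, with $n\geq2d$. No algorithm decides whether a finitely presented $k[\Gamma]$-module is zero. Equivalently, no algorithm decides whether a rectangular matrix over $k[\Gamma]$ has a left inverse.
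\end{coro}

\begin{proof}
The group $\Gamma$ acts on $\PGL_n(F)/U'$, for $U'$ compact open, with finitely many orbits and finite stabilizers. Hence $\V^\sharp$ is finitely generated and $\V_\Cc$ is finitely presented over $k[\Gamma]$. In the proof of Theorem \ref{theo:B}, choose $e$ to generate $\V^\sharp$ over $k[\Gamma]$, and choose the $\Xi_i$ with entries in $k[\Gamma]$. By \eqref{f:Xi}, the entries of $b(\Xi)e$ then generate $\rho(b)\V^\sharp$ over $k[\Gamma]$. So a presentation of the $k[\Gamma]$-module $V_w$ can be computed from $w$, and $V_w=0$ if and only if $w=1$.
\end{proof}

\begin{thebibliography}{FLLMR}

\bibitem[AHHV]{AHHV} N. Abe, G. Henniart, F. Herzig, M.-F. Vign\'eras, \emph{Questions on mod $p$ representations of reductive $p$-adic groups}, arXiv:1703.02063.

\bibitem[Boo]{Boo} W. Boone, \emph{The word problem}, Ann. of Math. 70 (1959).

\bibitem[BP]{BP} C. Breuil, V. Pa\v{s}k\={u}nas, \emph{Towards a modulo $p$ Langlands correspondence for $\GL_2$}, Mem. Amer. Math. Soc. 216 (2012).

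\bibitem[BW]{BW} M. Bridson, H. Wilton, \emph{The triviality problem for profinite completions}, Invent. Math. 202 (2015).

\bibitem[BT]{BT} F. Bruhat, J. Tits, \emph{Groupes r\'eductifs sur un corps local I}, Publ. Math. IH\'ES 41 (1972).

\bibitem[CL]{CL} R. Carter, G. Lusztig, \emph{Modular representations of finite groups of Lie type}, Proc. London Math. Soc. 32 (1976).

\bibitem[Em]{Em} M. Emerton, \emph{Ordinary parts of admissible representations of $p$-adic reductive groups II}, Ast\'erisque 331 (2010).

\bibitem[EGH]{EGH} M. Emerton, T. Gee, E. Hellmann, \emph{An introduction to the categorical $p$-adic Langlands program}, arXiv:2210.01404.

\bibitem[FLLMR]{FLLMR} Z. Feng, H. Lee, R. Li, V. McDonald, N. Reddy, \emph{Non-admissibility of some universal supersingular representations}, arXiv:2605.17836.

\bibitem[Hal]{Hall} M. Hall, \emph{Coset representations in free groups}, Trans. Amer. Math. Soc. 67 (1949).

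\bibitem[Hau]{Hau} J. Hauseux, \emph{Extensions entre s\'eries principales $p$-adiques et modulo $p$ de $G(F)$}, J. Inst. Math. Jussieu 15 (2016).

\bibitem[HV]{HV} G. Henniart, M.-F. Vign\'eras, \emph{Comparison of compact induction with parabolic induction}, Pacific J. Math. 260 (2012). We use the numbering of arXiv:1111.7276.

\bibitem[Her]{Her} F. Herzig, \emph{The classification of irreducible admissible mod $p$ representations of a $p$-adic $\GL_n$}, Invent. Math. 186 (2011).

\bibitem[Hey]{Hey} C. Heyer, \emph{The left adjoint of derived parabolic induction}, Math. Z. 305 (2023).

\bibitem[Hu]{Hu} Y. Hu, \emph{Diagrammes canoniques et repr\'esentations modulo $p$ de $\GL_2(F)$}, J. Inst. Math. Jussieu 11 (2012).

\bibitem[Le]{Le} D. Le, \emph{On some nonadmissible smooth irreducible representations for $\GL_2$}, Math. Res. Lett. 26 (2019).

\bibitem[Lub]{Lub} A. Lubotzky, \emph{Lattices in rank one Lie groups over local fields}, Geom. Funct. Anal. 1 (1991).

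\bibitem[Mih]{Mih} K. A. Mihailova, \emph{The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR 119 (1958).

\bibitem[Nov]{Nov} P. S. Novikov, \emph{On the algorithmic unsolvability of the word problem in group theory}, Trudy Mat. Inst. Steklov 44 (1955).

\bibitem[Oll]{Oll} R. Ollivier, \emph{Le foncteur des invariants sous l'action du pro-$p$-Iwahori de $\GL_2(F)$}, J. Reine Angew. Math. 635 (2009).

\bibitem[OS]{OS} R. Ollivier, P. Schneider, \emph{Pro-$p$ Iwahori-Hecke algebras are Gorenstein}, J. Inst. Math. Jussieu 13 (2014).

\bibitem[Pas]{Pas} V. Pa\v{s}k\={u}nas, \emph{Coefficient systems and supersingular representations of $\GL_2(F)$}, M\'em. Soc. Math. France 99 (2004).

\bibitem[Sch]{Sch} B. Schraen, \emph{Sur la pr\'esentation des repr\'esentations supersinguli\`eres de $\GL_2(F)$}, J. Reine Angew. Math. 704 (2015).

\bibitem[Ser]{Ser} J.-P. Serre, \emph{Trees}, Springer, 1980.

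\bibitem[Sho]{Sho} J. Shotton, \emph{The category of finitely presented smooth mod $p$ representations of $\GL_2(F)$}, Doc. Math. 25 (2020).

\bibitem[Slo]{Slo} A. M. Slobodskoi, \emph{Undecidability of the universal theory of finite groups}, Algebra i Logika 20 (1981).

\bibitem[Vig]{Vig} M.-F. Vign\'eras, \emph{Pro-$p$-Iwahori Hecke ring and supersingular $\ov{\mathbb F}_p$-representations}, Math. Ann. 331 (2005).

\bibitem[Wu]{Wu} Z. Wu, \emph{A note on presentations of supersingular representations of $\GL_2(F)$}, Manuscripta Math. 165 (2021).

\end{thebibliography}

\end{document}
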